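# Shock development from an analytic cusp singularity for hyperbolic systems in several space dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

For a hyperbolic system of conservation laws in any space dimension, we continue a real analytic blowup solution of cusp type past its singularity, as an entropy solution with one shock front. No symmetry is assumed, and all the Rankine–Hugoniot conditions hold. This solves the local shock development problem for the full compressible Euler equations in the analytic category.

## Résumé

Pour un système hyperbolique de lois de conservation en dimension quelconque, nous prolongeons une solution éclatée analytique de type cusp au-delà de sa singularité, en une solution entropique ayant un front de choc. Aucune symétrie n'est supposée. Le résultat s'applique aux équations d'Euler complètes.

## Introduction

This paper concerns the system in $\mathbf R^{d+1}$

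$$\partial_t f^0(u)+\partial_x f^1(u)+\sum_{j=2}^d\partial_{y_j}f^j(u)=0, \tag{0.1}$$

where $u\in\mathbf R^n$, $n\ge2$, $y=(y_2,\dots,y_d)$, the $f^j$ are real analytic and $Df^0$ is invertible. The main example is the Euler system of gas dynamics.

Alinhac [3], [4] described the breakdown of smooth solutions by a mechanism he called geometric blowup. The solution remains a smooth function of new variables $(s,t,y)$, and the singularity is carried by a change of variables $x=\phi(s,t,y)$ which has a cusp. For the Euler equations, shock formation without symmetry is now well understood, through the work of Christodoulou [10], Luk and Speck [20], Buckmaster, Shkoller and Vicol [7], Abbrescia and Speck [1], and Shkoller and Vicol [22]. See [2], [17] for recent progress. These results concern the classical solution, before any discontinuity is present.

The *shock development problem* asks for the continuation. One must construct a weak solution whose discontinuity starts with zero strength from the singular set, along a hypersurface which is itself unknown. The following cases have been solved.

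- In one space dimension: Lebaud [19], Chen and Dong [8], Ding and Yin [13], Yin and W. Zhu [26]; see also [9].
- For the Euler equations with spherical or azimuthal symmetry: Yin [24], Christodoulou and Lisibach [12], and Buckmaster, Drivas, Shkoller and Vicol [6].
- For one scalar equation in several dimensions: Yin and L. Zhu [25].
- For the *restricted* problem without symmetry, in which the jumps of entropy and vorticity are neglected and the flow is kept potential: Christodoulou [11].

The theory of shock fronts of Majda [21] and of Francheteau and Métivier [15] starts from data which already have a jump. So does Harabetian's construction [16] for piecewise analytic data. To our knowledge, the unrestricted problem for the Euler equations without symmetry has remained open in every class of regularity.

We solve it here when the incoming solution is real analytic in the variables $(s,t,y)$. The proof applies to any system with characteristics of constant multiplicity, for a shock in an extreme family.

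The result is local, and it has three limitations. We do not treat the $C^\infty$ case. We obtain uniqueness only in the function space used for the construction. Finally, as in [11], the hypothesis bears on the incoming blowup solution: we show that analytic ones are plentiful, but we do not prove that all analytic Cauchy data which form a cusp produce one.

## I. Results and method of proof

**1.** For $\eta\in\mathbf R^{d-1}$, set

$$A^j=(Df^0)^{-1}Df^j,\qquad A(u,\eta)=A^1(u)-\sum_{j\ge2}\eta_jA^j(u).$$

We assume the following.

**(CM)** For $(u,\eta)$ near $(u_0,0)$, the matrix $A(u,\eta)$ is diagonalizable, with real eigenvalues $\lambda_0<\lambda_1<\dots<\lambda_m$ of constant multiplicities $n_k$, and $n_0=1$.

The eigenvalues $\lambda_k$ and the spectral projectors $\Pi_k$ are then analytic. A hypersurface $x=\psi(t,y)$ is $k$-characteristic if $\psi_t=\lambda_k(u,\psi_y)$. The shock will belong to the family $\lambda_0$. The fastest family, if simple, is reduced to this case by changing $x$ to $-x$.

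An *analytic cusp solution* is a pair $(\phi,v)$, real analytic in $(s,t,y)$ near the origin, with $v(0)=u_0$, which solves

$$\phi_s\Big(v_t+\sum_{j\ge2}A^j(v)v_{y_j}\Big)+\big(A(v,\phi_y)-\phi_t\big)v_s=0 \tag{1.1.1}$$

and satisfies at the origin

$$\begin{gathered}\phi=\phi_s=\phi_{ss}=0,\qquad \phi_y=\phi_{sy}=0,\qquad \phi_{sss}>0,\qquad \phi_{st}<0,\\ \phi_t=\lambda_0(u_0,0),\qquad v_s\ne0 .\end{gathered} \tag{C}$$

Let $\Phi(s,t,y)=(t,\phi,y)$. Equation (1.1.1) says that the function $\bar u$ defined by $\bar u\circ\Phi=v$ solves (0.1) on each branch where $\phi_s\neq0$. The conditions on $\phi$ in the first line of (C) hold, after a rotation, at a first blowup point satisfying condition (H) of [4].

The set $\{\phi_s=\phi_{ss}=0\}$ is an analytic graph $s=s_c(y)$, $t=t_c(y)$. Its image $\Gamma$ under $\Phi$ is the *crease*. For $t\le t_c(y)$ the function $\bar u$ is single valued, and its gradient is unbounded near $\Gamma$. For $t>t_c(y)$ it has three branches in a cuspidal region. We denote by $\bar u_-$ and $\bar u_+$ the branches given by the smallest and the largest root $s$.

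**SHOCK DEVELOPMENT THEOREM 1.1.1.** *Assume* (CM), *and let $(\phi,v)$ be an analytic cusp solution. In a full neighbourhood of the origin there exist a bounded weak solution $u$ of* (0.1) *and a hypersurface*

$$\Sigma=\{x=\psi(t,y),\ t>t_c(y)\}$$

*with the following properties.*

i) *$u=\bar u$ for $t\le t_c(y)$. The hypersurface $\Sigma$ is analytic, and of class $C^1$ up to its boundary, which is $\Gamma$.*

ii) *$u$ is locally Lipschitz outside $\Sigma\cup\Gamma$, and up to $\Sigma$ from each side.*

iii) *The traces $u_\pm$ of $u$ from $\pm(x-\psi)>0$ satisfy the $n$ Rankine–Hugoniot conditions and the Lax inequalities*

$$\lambda_0(u_+,\psi_y)<\psi_t<\lambda_0(u_-,\psi_y),\qquad \psi_t<\lambda_1(u_\pm,\psi_y).$$

iv) *If* (0.1) *has an entropy which is a strictly convex function of $f^0(u)$, then $u$ satisfies the corresponding entropy inequality near the origin.*

The next theorem describes this solution.

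**STRUCTURE THEOREM 1.1.2.** *Put $T=t-t_c(y)$. There are analytic hypersurfaces $\Sigma_k=\{x=\psi_k(t,y),\ T>0\}$, $1\le k\le m$, issuing from $\Gamma$, with $\psi<\psi_1<\dots<\psi_m$, such that:*

i) *$\Sigma_k$ is $k$-characteristic for $u$.*

ii) *For $T>0$ we have $u=\bar u_-$ if $x<\psi$, and $u=\bar u_+$ if $x\ge\psi_m$. In between, $u=\bar u_++O(T)$.*

iii) *With an analytic vector $R(y)\neq0$,*

$$\psi=\phi(s_c(y),t,y)+O(T^2),\qquad u_+-u_-=T^{1/2}R(y)+O(T).$$

Consider the Euler equations for a polytropic gas with positive density and pressure. Then (CM) holds with $m=2$ and $n_1=d$, and the physical entropy gives a convex entropy. The hypersurface $\Sigma_1$ is made of particle paths, and $\Sigma_2$ is a sound front. The entropy jump of a weak shock is of third order in its strength, so it is here of exact order $T^{3/2}$. The incoming flow may have vorticity and variable entropy.

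**2.** The proof rests on Alinhac's idea of replacing a singular solution by a singular change of variables. We use it twice. The map $\Phi$ makes the incoming solution analytic. A second change opens up the crease and separates the two scales of the problem: the cusp has width $T^{3/2}$, while the waves emitted by the shock fill a region of width $T$. There are four steps.

*Step 1: Normalization of the cusp.* We straighten $\Gamma$ and bring $\phi$ to the form $s^3-st+\cdots$.

*Step 2: Blowup of the free boundary problem.* We look for $u=v+w$ behind the shock. In the variables $\rho=-\log(st)$ and $B=\log(s^3/t)$, the crease is sent to $\rho=+\infty$, and $\rho$ increases along all backward characteristics. We then straighten $\Sigma$ and the $\Sigma_k$, using a real variable $\theta$.

*Step 3: Estimates for the linear problem.* We keep $\theta$ real and let $(\rho,y)$ be complex. In a suitable domain, integration along the model characteristics gains a full derivative. No energy estimate is needed, so the degeneracy of the stability of weak shocks plays no role.

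*Step 4: The nonlinear problem and the return to $u$.* All remaining terms are exponentially small in $\rho$, and the contraction principle applies.

Weighting holomorphic functions by the distance to the boundary is Nagumo's device; see Walter [23]. The Cauchy–Kovalevskaya method was applied to Fuchsian equations by Baouendi and Goulaouic [5], and to shocks in [16]. The pattern of one shock accompanied by weak characteristic singularities is known from the symmetric case [6].

## II. Step 1: Normalization of the cusp

**1.** *New variables.* Condition (C) gives $\nabla t_c(0)=0$. We take as new variables

$$t-t_c(y),\qquad \kappa_1(y)\big(x-\phi(s_c(y),t,y)\big),\qquad y,\qquad \kappa_2(y)\big(s-s_c(y)\big),$$

and keep the old names. The positive analytic functions $\kappa_1,\kappa_2$ can be chosen so that

$$\phi=s^3-st\quad\text{modulo the ideal }(s^4,s^2t,st^2). \tag{2.1.1}$$

The matrices $A^j$ now depend also on $z=(t,x,y)$. Equation (1.1.1) keeps its form, because it expresses (0.1) on the dense set where $\phi_s\ne0$.

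Assumption (CM) is preserved as well. A graph with slopes $(\tau,\eta)$ in the new variables has slopes $(\tilde\tau,\tilde\eta)$ in the old ones. At $z=0$,

$$\tilde\tau=\lambda_0(u_0,0)+\tau/\kappa_1(0),\qquad \tilde\eta=\eta/\kappa_1(0).$$

The implicit function theorem therefore solves $\tilde\tau=\lambda_k(u,\tilde\eta)$ in the form $\tau=\lambda_k(u,z,\eta)$. This is an eigenvalue of the new matrix $A(u,z,\eta)$, with an eigenspace of dimension $n_k$. The Lax inequalities are unchanged.

Set

$$u_c(y)=v(0,0,y),\qquad R_0(y)=v_s(0,0,y),\qquad A_c(y)=A(u_c(y),(0,0,y),0).$$

By (1.1.1), $A_cR_0=0$. Hence the eigenvalues of $A_c$ are $0=\mu_0<\mu_1(y)<\dots<\mu_m(y)$. For $k\geq1$, let the columns of $R_k(y)$ be an analytic basis of the $k$-th eigenspace. Let $L_0,\dots,L_m$ be the corresponding blocks of rows of $(R_0,\dots,R_m)^{-1}$.

We also put

$$a=t/s^2,\qquad b=s^3/t,\qquad K(u)=A(u,\Phi,\phi_y)-\phi_t .$$

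Note that $ab=s$.

The symbol $\{p_1,\dots,p_l\}$ stands for a sum $\sum p_iG_i$ with bounded holomorphic coefficients $G_i$. If $p_i$ is a vector, any of its components may occur. For the moment the $G_i$ are functions of $(s,a,y)$, with $|a|<5/2$ and $s,y$ small.

**LEMMA II.1.** *We have*

$$\phi_s=s^2(3-a+\{s\}),\qquad \phi_t=-s+\{s^2\},\qquad \phi_y=\{s^4\},$$

$$K(v)=A_c+\{s\},\qquad L_0K(v)R_0=\{s^2\}.$$

*On the crease,*

$$\partial_u\lambda_0\cdot R_0=L_0(\partial_uA\cdot R_0)R_0=-1.$$

*Proof.* The first line follows from (2.1.1). Since $v=u_c+sR_0+\{s^2\}$,

$$K(v)=A_c+s(\partial_uA\cdot R_0+I)+\{s^2\}.$$

By (1.1.1), $K(v)v_s=\{s^2\}$. Moreover $L_0K(v)=\{s\}$ and $v_s-R_0=\{s\}$. Therefore $L_0K(v)R_0=\{s^2\}$. Comparison with the expansion of $K(v)$ gives the last formula. ∎

In particular, $\lambda_0$ is genuinely nonlinear.

**2.** *The jump relations.* In the definition of $A(u,z,\eta)$, replace each $Df^j(u)$, $0\le j\le d$, by its mean on the segment $[\hat u,u]$. This gives a matrix $\bar A(u,\hat u,z,\eta)$, symmetric in $(u,\hat u)$ and equal to $A$ for $u=\hat u$. The Rankine–Hugoniot conditions on $x=\psi(t,y)$ read

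$$\big(\bar A(u,\hat u,z,\psi_y)-\psi_t\big)(u-\hat u)=0.$$

Let $\sigma$ be the simple eigenvalue of $\bar A$ near $0$, and let $\bar\Pi$ be its projector. The matrix $(L_k)_{k\ge1}$ is injective on the range of $I-\bar\Pi$. So the jump relations follow from

$$\psi_t=\sigma,\qquad L_k(I-\bar\Pi)(u-\hat u)=0\quad(1\le k\le m). \tag{2.2.1}$$

By symmetry, the first order Taylor terms of $\sigma$ and $\bar\Pi$ at $u=\hat u=u_c$ involve the states only through $u+\hat u-2u_c$. At that point $\partial_u\sigma=\frac12\partial_u\lambda_0$.

**3.** *Existence of cusp solutions.* This paragraph is not used in the proofs. In the original variables, (1.1.1) follows from the blowup system

$$\phi_t=\lambda_0(v,\phi_y),\qquad \Pi_0\Big(v_t+\sum A^jv_{y_j}\Big)=0,\qquad (I-\Pi_0)\big[\text{left side of (1.1.1)}\big]=0,$$

which is of the kind studied in [3]. If $\phi_s(0)=0$, the hypersurface $\{t=s\}$ is noncharacteristic at the origin. Indeed, the three equations determine successively the transversal derivative of $\phi$ and the two components of that of $v$. Hence the Cauchy–Kovalevskaya theorem applies.

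If $\lambda_0$ is genuinely nonlinear, one solution is the plane simple wave

$$v=V(s),\qquad \phi=s^3+t\lambda_0(V(s),0),$$

where $V$ is the integral curve of the eigenvector with $\lambda_0(V(s),0)=\lambda_0(u_0,0)-s$.

Any small analytic perturbation of its data on $\{t=s\}$ gives a solution which still has a crease. It satisfies (C) after a translation and a small linear change of $(t,x,y)$, and these preserve (CM). Thus analytic cusp solutions depend on arbitrary analytic functions of $d$ variables. Taking Taylor polynomials as data, one also realizes any finite jet of any $C^\infty$ solution of the blowup system satisfying (C).

## III. Step 2: Blowup of the free boundary problem and reduction to a fixed domain

**1.** *The equation behind the shock.* On the side $s>0$, $t>0$, we write $u\circ\Phi=v+w$. Put $P=t\partial_t$, $Q=s\partial_s$ and $Y_j=\partial_{y_j}$, in the variables $(s,t,y)$. Subtracting the equation for $v$, we see that (0.1) is equivalent to $\mathcal E=0$, where

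$$\begin{aligned}\mathcal E={}&\frac1tPw+\frac1{s\phi_s}K(v+w)Qw+\sum A^j(v+w)Y_jw\\&+\sum\big(A^j(v+w)-A^j(v)\big)v_{y_j}+\frac1{\phi_s}\big(K(v+w)-K(v)\big)v_s .\end{aligned} \tag{3.1.1}$$

We decompose

$$w=\frac{w_0}{3-a}R_0+\sum_{k\ge1}R_kw_k,\qquad w'=(w_1,\dots,w_m),\qquad W=(w_0,w'). \tag{3.1.2}$$

In the next lemma, the coefficients in braces are functions of $(s,a,b,y,w)$, with $b$ bounded and $w$ small. The notation $\{\cdots\}(q_1,q_2,\dots)$ means a linear combination of the $q_i$ with such coefficients.

**LEMMA III.1.** *We have*

$$s\phi_s\mathcal E=3bPw+A_cQw+\{s,w\}(w,Pw,Qw,Yw), \tag{3.1.3}$$

$$(3-a)tL_0\mathcal E=Pw_0+\{1\}(w',Qw')+\{s,w,w/b\}(W,QW,YW). \tag{3.1.4}$$

*Proof.* a. Formula (3.1.3) follows from Lemma II.1, since

$$s\phi_s/t=b(3-a+\{s\})=3b+\{s\}.$$

b. We multiply the five terms of (3.1.1) by $(3-a)tL_0$. Since $Pa=a$, the first gives

$$Pw_0+\frac a{3-a}w_0.$$

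The second gives $b^{-1}(1+\{s\})L_0K(v+w)Qw$. Here

$$L_0K(v+w)=L_0K(v)+\{w\},\qquad L_0K(v)R_0=\{s^2\},\qquad L_0K(v)R_k=\{s\}.$$

As $s/b=a$, this term has the form of the remainders in (3.1.4). The third and fourth terms also have this form, because they carry the factor $t=as^2$.

The fifth term gives

$$aL_0(\partial_uA\cdot w)R_0+\{s,w\}(w)=-\frac a{3-a}w_0+\{1\}(w')+\{s,w\}(w).$$

The two explicit multiples of $w_0$ cancel. ∎

**2.** *Logarithmic variables.* Let $\rho=-\log(st)$ and $B=\log b$. Then

$$s=e^{(B-\rho)/4},\qquad t=e^{-(B+3\rho)/4},\qquad a=e^{-(3B+\rho)/4},\qquad b=e^B. \tag{3.2.1}$$

We have $P=-\partial_\rho-\partial_B$ and $Q=-\partial_\rho+3\partial_B$. Hence, for $0\le k\le m$,

$$3bP+\mu_kQ=-(3b+\mu_k)(\partial_\rho+g_k\partial_B),\qquad g_k=\frac{3(b-\mu_k)}{3b+\mu_k}. \tag{3.2.2}$$

In particular $g_0=1$. The field (3.2.2) annihilates $s^3-\mu_kt$.

**3.** *The fixed domain.* We expect the shock near $a=1$, that is, near $B=-\rho/3$. We expect $\Sigma_k$ near $b=\mu_k$.

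Let $\theta\in[-1,m]$. Let $B^0(\theta,\rho,y)$ be affine in $\theta$ between consecutive integers, with

$$B^0(-1)=-\rho/3,\qquad B^0(0)=-\log\rho,\qquad B^0(k)=\log\mu_k(y)\quad(1\le k\le m).$$

The vertex $\theta=0$ has no physical meaning. It serves to keep $b$ nearly real, or else very small, when $\rho$ is complex.

The free boundaries are described by unknown functions $\alpha_{-1},\alpha_1,\dots,\alpha_m$ of $(\rho,y)$. We put $\alpha_0=0$, let $\alpha(\theta,\rho,y)$ be the piecewise affine interpolation of the $\alpha_i$, and substitute

$$B=B^0+\alpha .$$

From now on the independent variables are $(\theta,\rho,y)$, and $s,t,a,b$ are given by (3.2.1). A superscript $0$ indicates that $B^0$ is used in place of $B$. With $D=B_\theta^{-1}\partial_\theta$,

$$P=-\partial_\rho+(B_\rho-1)D,\qquad Q=-\partial_\rho+(B_\rho+3)D,\qquad Y_j=\partial_{y_j}-B_{y_j}D. \tag{3.3.1}$$

A hypersurface $\theta=$ const, viewed as a graph $x=x(t,y)$, has slopes

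$$\tau=\phi_t+\frac{s\phi_s}t\,\frac{1-B_\rho}{3+B_\rho},\qquad \eta=\phi_y+\frac{s\phi_sB_y}{3+B_\rho}. \tag{3.3.2}$$

The coefficient of $Dw$ in $s\phi_s\mathcal E$ is

$$M=(3+B_\rho)\big(A(v+w,z,\eta)-\tau\big),\qquad z=\Phi(s,t,y). \tag{3.3.3}$$

**4.** *The boundary conditions.* At $\theta=-1$ we have $a=e^{-3\alpha/4}$. Moreover,

$$\phi(\varsigma s,t,y)-\phi(s,t,y)=s^3(\varsigma-1)\big(\varsigma^2+\varsigma+1-a+O(s)\big).$$

The last factor has a simple root $\varsigma(s,a,y)$ near $-1$. We set $\hat s=\varsigma s$ and $\hat v=v(\hat s,t,y)$. This is the state ahead of the shock.

The problem is to find the $\alpha_i$ and a function $W$, continuous in $\theta$, such that:

- **(P1)** $\mathcal E=0$ for noninteger $\theta$, and $W=0$ at $\theta=m$.
- **(P2)** $\tau=\lambda_k(v+w,z,\eta)$ at $\theta=k$, for $1\le k\le m$.
- **(P3)** At $\theta=-1$, the relations (2.2.1) hold with $u=v+w$, $\hat u=\hat v$ and $(\psi_t,\psi_y)=(\tau,\eta)$.

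Write $\nabla=(\partial_\rho,\partial_y)$. In the next lemma the coefficients are functions of the small variables $(s,y,w,\alpha,\nabla\alpha)$. The symbol $\alpha^2$ stands for a product of two factors taken from $\alpha$ and $\alpha_\rho$.

**LEMMA III.4.** *At $\theta=k\ge1$,*

$$\frac3{4\mu_k}(\lambda_k-\tau)=\partial_\rho\alpha_k-\tfrac34\alpha_k-H_k,\qquad H_k=\{s,w,\alpha^2\}. \tag{3.4.1}$$

*At $\theta=-1$,*

$$\frac8{9s}(\sigma-\tau)=\partial_\rho\alpha_{-1}-\tfrac43\alpha_{-1}-H_{-1},\qquad H_{-1}=\{s,w/s,\alpha^2\}, \tag{3.4.2}$$

$$L_k(I-\bar\Pi)(v+w-\hat v)=w_k-q_k,\qquad q_k=\{s^3,s^2\alpha,sw,w^2\}. \tag{3.4.3}$$

*Proof.* In both cases $\eta=\{s^3\}$ and $z-(0,0,y)=\{s^2\}$.

a. At $\theta=k$ we have $b=\mu_ke^\alpha$ and $B_\rho=\alpha_\rho$. Hence

$$\tau=\mu_k\big(1+\alpha-\tfrac43\alpha_\rho\big)+\{s,\alpha^2\},\qquad \lambda_k=\mu_k+\{s,w\}.$$

This gives (3.4.1).

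b. At $\theta=-1$ we have $B_\rho=-\frac13+\alpha_\rho$. Hence

$$\frac{s\phi_s}t=s\big(2+\tfrac94\alpha+\{s,\alpha^2\}\big),\qquad \frac{1-B_\rho}{3+B_\rho}=\tfrac12-\tfrac9{16}\alpha_\rho+\{\alpha^2\},$$

and so

$$\tau=\tfrac98s(\alpha-\alpha_\rho)+s\{s,\alpha^2\}.$$

The equation for $\varsigma$ gives

$$s+\hat s=s\big(\tfrac34\alpha+\{s,\alpha^2\}\big).$$

By Lemma II.1 and the symmetry of $\sigma$,

$$\sigma=-\tfrac12(s+\hat s)+\{s^2,w\}.$$

These three formulas give (3.4.2).

c. By the symmetry of $\bar\Pi$ and the formula for $s+\hat s$,

$$\bar\Pi=R_0L_0+\{s^2,s\alpha,w\}.$$

Taylor's formula gives

$$v-\hat v=(s-\hat s)\big(R_0+\{s+\hat s,s^2\}\big)=(s-\hat s)R_0+\{s^3,s^2\alpha\}.$$

Since $L_kR_0=0$ and $L_kw=w_k$, we obtain (3.4.3). ∎

## IV. Step 3: Existence and estimates for the linear problem

**1.** *The complex domain and the norms.* Fix $\epsilon=10^{-3}$. For complex $\rho$, put

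$$r=\operatorname{Re}\rho,\qquad h=r-|\rho|^{3/4}.$$

For small $\delta>0$, define

$$\Delta=\delta-|y|-e^{-\epsilon h},\qquad \Omega=\{(\rho,y)\in\mathbf C\times\mathbf C^{d-1}:\Delta>0\}.$$

In what follows, **all constants are independent of $\delta$**. In $\Omega$ we have $e^{-\epsilon r}<\delta$ and $|\rho|\le r^{4/3}$. Any fixed power of $|\rho|$ is therefore bounded by $Ce^{\epsilon r}$.

All functions are holomorphic in $(\rho,y)\in\Omega$, while $\theta$ stays real. For $j\ge-1$, let

$$|F|_{j,\gamma}=\sup e^{\gamma r}\Big(\sum_{0\le i\le j}|\nabla^iF|+\Delta^{1/2}|\nabla^{j+1}F|\Big).$$

The supremum is over $\Omega$, and also over noninteger $\theta$ if $F$ depends on $\theta$. The function $\Delta$ has Lipschitz constant at most $2$, so Cauchy's inequality gives

$$|\nabla^{j+2}F|\le C|F|_{j,\gamma}\,e^{-\gamma r}\Delta^{-3/2}. \tag{4.1.1}$$

For $j\ge0$, Leibniz's rule gives

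$$|FG|_{j,\gamma+\gamma'}\le C|F|_{j,\gamma}|G|_{j,\gamma'}.$$

By the chain rule, boundedness of $|\cdot|_{j,0}$ is preserved by composition with a holomorphic function, provided the values stay in a compact subset of its domain.

Let $\omega(\theta)$ be the distance from $\theta$ to $\mathbf Z$, and put $\omega_0=\omega$. For $k\ge1$, let $\omega_k=1$ if $|\theta-k|\le\frac12$, and $\omega_k=\omega$ otherwise. We measure solutions and right-hand sides by

$$\|p\|_\gamma=|p|_{1,\gamma}+|p_\theta|_{0,\gamma}+|\omega p_{\theta\theta}|_{-1,\gamma},\qquad [F]_{k,\gamma}=|F|_{0,\gamma}+|\omega_kF_\theta|_{-1,\gamma}.$$

Solutions are continuous on $[-1,m]\times\Omega$ and of class $C^2$ for noninteger $\theta$. Right-hand sides are of class $C^1$ for noninteger $\theta$.

**2.** *The model characteristics.* For $\alpha=0$, the field $\partial_\rho+g_k\partial_B$ of (3.2.2) becomes

$$X_k=\partial_\rho+c_k\partial_\theta,\qquad c_k=\frac{g_k^0-B^0_\rho}{\ell},\qquad \ell=B^0_\theta .$$

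It annihilates $I_k=(s^0)^3-\mu_kt^0$. Below, the sign $\pm$ is $+$ if $k=0$ or $\theta>k$, and $-$ otherwise.

**LEMMA IV.2.1.** *For small $\delta$ and noninteger $\theta$, the following hold in $\Omega$.*

i) *For $\theta<0$, we have $\pm1/c_k=\kappa\rho+O(\log|\rho|)$, with $\kappa=\kappa(\theta)\in[\frac19,\frac13]$. For $\theta>0$, we have $|\arg(\pm c_k)|\le\pi/4$.*

ii) *$|c_k|\ge C^{-1}|\rho|^{-1}\omega/\omega_k$ and $|\partial_\theta c_k|\le C$. For $k\ge1$, we have $|3b^0+\mu_k|\ge C^{-1}$, and $c_k\to0$ as $\theta\to k$.*

iii) *$|\partial_\rho\log I_k|\ge C^{-1}$, and $|\nabla^i\log I_k|+|\nabla^i\log c_k|\le C_i$ for $i\ge1$.*

*Proof.* We work in a fixed domain $\Omega^*=\{h>h^*,\ |y|<\delta^*\}$, with $h^*$ large and $\delta^*$ small. For small $\delta$, it contains a ball of fixed radius about each point of $\Omega$.

a. Let $-1<\theta<0$. Then

$$\ell=\rho/3-\log\rho,\qquad B^0_\rho=\theta/3+O(|\rho|^{-1}),\qquad |b^0|\le|\rho|^{-1}.$$

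Thus $g_k^0=-3+O(|\rho|^{-1})$ for $k\ge1$, while $g_0=1$. This gives i), with $\kappa=1/(9+\theta)$ for $k\ge1$ and $\kappa=1/(3-\theta)$ for $k=0$.

b. Let $\theta>0$. On the successive intervals, $\ell$ equals $\log(\mu_1\rho)$ or $\log(\mu_{i+1}/\mu_i)$. These numbers are bounded below in modulus, and their arguments are as small as we wish. Also $B^0_\rho=-(1-\theta)/\rho$ on $(0,1)$, and $B^0_\rho=0$ for $\theta>1$. This settles i) for $k=0$.

For $k\ge1$, put $\zeta=B^0-\log\mu_k$. Then $\pm\zeta$ is a combination of the values of $\ell$ with nonnegative coefficients. So it has small argument, and $|\zeta|\ge C^{-1}|\theta-k|$. We have

$$g_k^0=G(\zeta),\qquad G(\zeta)=\frac{3(e^\zeta-1)}{3e^\zeta+1}.$$

In a thin double sector about the real axis, $|3e^\zeta+1|$ is bounded below and $|G'(\zeta)|\le Ce^{-|\operatorname{Re}\zeta|}$. Hence $G(\zeta)/G(\operatorname{Re}\zeta)$ is uniformly close to $1$. The real number $G(\operatorname{Re}\zeta)$ has the sign $\pm$, and its modulus is comparable to $\min(1,|\zeta|)$.

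Since $|B^0_\rho|\le\min(1,|\theta-k|)/|\rho|$, the term $B_\rho^0$ is negligible compared with $g_k^0$. This proves i).

c. The same computations prove ii), if we note that $|\ell|\le C|\rho|$ and $\partial_\theta c_k=\partial_Bg_k-\ell_\rho/\ell$.

d. We have

$$\partial_\rho\log I_k=-\tfrac34\big(1-B^0_\rho/g_k^0\big).$$

By a and b, this is bounded above and below in modulus.

The derivative $\partial_y\log I_k$ is bounded too. This is clear for $k=0$. For $k\geq1$, write $I_k=t^0\mu_k(e^\zeta-1)$ and use $|\partial_y\zeta|\le C\min(1,|\theta-k|)$.

Finally, $\log(\pm c_k)$ has bounded imaginary part in $\Omega^*$, by i). Interior estimates for holomorphic functions now give iii) in $\Omega$. ∎

A *backward characteristic* of $X_k$ is a solution of $d\rho/d\theta=1/c_k$, with $y$ fixed and $\theta$ real, followed in the direction $\pm d\theta>0$. It runs towards $\theta=m$ if the sign is $+$, and towards $\theta=-1$ if the sign is $-$.

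**LEMMA IV.2.2.** *Backward characteristics, and half-lines $\rho+\mathbf R_+$, remain in $\Omega$. The functions $r$ and $\Delta$ increase along them. For $\gamma\ge2\epsilon$, the integrals along such a curve satisfy*

$$\int e^{-\gamma r}\Delta^{-1/2}|d\rho|\le Ce^{-(\gamma-2\epsilon)r},\qquad \int e^{-\gamma r}\Delta^{-3/2}|d\rho|\le Ce^{-(\gamma-2\epsilon)r}\Delta^{-1/2},$$

*where the right-hand sides are taken at the initial point.*

*Proof.* If $|\arg d\rho|\le\pi/4$, then $dr>0$ and $dh\ge|d\rho|/2$.

For $\theta<0$, Lemma IV.2.1 i) and the inequality $r>|\rho|^{3/4}$ give $dr>0$ and

$$\frac{dh}{|d\theta|}\ge\kappa\big(r-\tfrac34|\rho|^{3/4}\big)-C\log|\rho|\ge C^{-1}|\rho|^{3/4}.$$

In all cases, therefore, $dh\ge C^{-1}|\rho|^{-1/4}|d\rho|$. Since $d\Delta=\epsilon e^{-\epsilon h}dh$ and $h\le r$, we get

$$|d\rho|\le Ce^{2\epsilon r}\,d\Delta.$$

Both estimates follow by integration in $\Delta$.

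A characteristic does reach $\theta=m$ or $\theta=-1$. Indeed, it moves away from the zero of $c_k$, so $1/c_k$ grows at most linearly in $|\rho|$ along it. ∎

**3.** *Solution of the transport equations.*

**PROPOSITION IV.3.1.** *Let $\frac45\le\gamma\le1$ and $[F]_{k,\gamma}<\infty$. If $k\ge1$, let also $q(\rho,y)$ be given with $|q|_{1,\gamma}<\infty$. In that case, assume that $F$ is continuous across $\theta=k$, and that it vanishes there if $k=m$. Then the problem*

$$X_kp=F,\qquad p|_{\theta=m}=0,\qquad p|_{\theta=-1}=q\ \text{ (if }k\ge1)$$

*has a solution, depending linearly on the data, with*

$$\|p\|_{\gamma-6\epsilon}\le C\big([F]_{k,\gamma}+|q|_{1,\gamma}\big).$$

*The term in $q$ is omitted for $k=0$.*

*Proof.* We may assume that the data have norm at most $1$. We define $p$ by integration along backward characteristics, excluding for the moment $\theta=k$ when $k\ge1$.

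a. *Derivatives in $(\rho,y)$.* Put

$$Z_0=(\partial_\rho\log I_k)^{-1}\partial_\rho,\qquad Z_j=\partial_{y_j}-(\partial_{y_j}\log I_k)Z_0 .$$

The fields $c_k^{-1}X_k$, $Z_0$, $Z_j$ are the coordinate fields of $(\theta,\log I_k,y)$, so they commute. The $Z$ are continuous across the integers which a characteristic meets. By Lemma IV.2.1 iii), the derivatives $Z^\nu$ and $\nabla^\nu$ up to any given order control each other.

If $X_k\tilde p=\tilde F$, then along a characteristic

$$|d(Z^\nu\tilde p)|=|Z^\nu(\tilde F/c_k)|\,|d\theta|\le C\sum_{i\le|\nu|}|\nabla^i\tilde F|\,|d\rho| .$$

We integrate up to a fixed final value of $\theta$, and use (4.1.1) and Lemma IV.2.2. For $j=0,1$ and $\gamma'\ge2\epsilon$, this gives

$$|\tilde p|_{j,\gamma'-2\epsilon}\le C\big(|\tilde F|_{j-1,\gamma'}+|\tilde p_{\rm final}|_{j,\gamma'-2\epsilon}\big). \tag{4.3.1}$$

In particular, $|p|_{1,\gamma-2\epsilon}\le C$.

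b. *The derivative in $\theta$ away from the zero of $c_k$.* If $k=0$ or $|\theta-k|\ge\frac12$, we use $p_\theta=(F-p_\rho)/c_k$. By Lemma IV.2.1, $|p_\theta|_{0,\gamma-3\epsilon}\le C$ there.

c. *The derivative in $\theta$ near that zero.* Let $k\ge1$ and $0<|\theta-k|\le\frac12$. Set

$$J=\partial_\theta I_k=\tfrac14\ell\,t^0(3b^0+\mu_k).$$

In this region $|\operatorname{Re}B^0|\le C+\log|\rho|$. So $e^{3\rho/4}J$ and its inverse are bounded by a power of $|\rho|$, and so are their gradients.

Differentiating $X_kp=F$ and $X_kI_k=0$ in $\theta$, we find

$$X_k(p_\theta/J)=F_\theta/J .$$

Here $\omega_k=1$, so $|F_\theta/J|_{-1,\gamma-3/4-\epsilon}\le C$.

We apply (4.3.1) with $j=0$ and $\gamma'=\gamma-\frac34-2\epsilon$. The final values are taken at $|\theta-k|=\frac12$, where b controls them. Since $\gamma\ge\frac45$, we do have $\gamma'\ge2\epsilon$. Multiplying the result by $J$, we obtain $|p_\theta|_{0,\gamma-5\epsilon}\le C$.

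d. *The second derivative.* We have

$$c_kp_{\theta\theta}=F_\theta-p_{\theta\rho}-(\partial_\theta c_k)p_\theta,\qquad |\omega/c_k|\le C|\rho|\,\omega_k.$$

Hence $|\omega p_{\theta\theta}|_{-1,\gamma-6\epsilon}\le C$.

e. *Continuity at $\theta=k\geq1$.* By c, the function $p$ has one-sided limits there, locally uniformly in $\Omega$, and $c_kp_\theta\to0$. Each limit solves $\partial_\rho p=F|_{\theta=k}$ and tends to $0$ as $r\to\infty$. So each equals

$$-\int_0^\infty F(k,\rho+\xi,y)\,d\xi.$$

The two limits agree, and for $k=m$ the limit is zero. ∎

The equations for the free boundaries are simpler.

**PROPOSITION IV.3.2.** *For fixed $\kappa\ge0$ and $\gamma\ge2\epsilon$, the function*

$$\beta(\rho,y)=-\int_0^\infty e^{-\kappa\xi}H(\rho+\xi,y)\,d\xi$$

*solves $\partial_\rho\beta-\kappa\beta=H$, and $|\beta|_{2,\gamma-2\epsilon}\le C|H|_{1,\gamma}$.*

*Proof.* Differentiate up to three times under the integral sign, and apply (4.1.1) and Lemma IV.2.2. ∎

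## V. Step 4: The nonlinear problem and the return to the solution

**1.** *The fixed point.* Let $\mathcal X$ be the complex Banach space of all

$$U=(W,\alpha_{-1},\alpha_1,\dots,\alpha_m)\quad\text{with } W|_{\theta=m}=0,$$

normed by

$$\|U\|=\|w_0\|_{3/4}+\sum_{k\ge1}\|w_k\|_{5/6}+\sum_i|\alpha_i|_{2,1/5}.$$

The $\alpha_i$ have one more derivative than $W$, because the jump relations contain the slope of the shock.

Let $\|U\|\le1$ and let $\delta$ be small. Since $-r/3\le\operatorname{Re}B^0\le C$, formulas (3.2.1) give

$$|a|\le2,\qquad |b|\le C,\qquad |s|\le Ce^{-r/4},\qquad |1/b|\le Ce^{r/3}. \tag{5.1.1}$$

So all the expressions of Part III are defined. The identities proved there remain valid for complex $(\rho,y)$, with $P,Q,Y_j$ defined by (3.3.1). From (3.1.2) we get $\|w\|_{3/4-\epsilon}\le C$.

For $k\ge1$, define the following functions of $(\rho,y)$:

$$\Lambda_k=L_k\Pi_k(v+w,z,\eta)\big|_{\theta=k},\qquad N_k=\Lambda_kM|_{\theta=k}.$$

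By (3.3.3),

$$N_k=\big[(3+B_\rho)(\lambda_k-\tau)\big]_{\theta=k}\,\Lambda_k . \tag{5.1.2}$$

Thus $N_k$ vanishes when (P2) holds. We now define $F_0,\dots,F_m$ by

$$(3-a)tL_0\mathcal E=-(X_0w_0-F_0), \tag{5.1.3}$$

$$s\phi_s\Lambda_k\mathcal E-N_kDw=-(3b^0+\mu_k)(X_kw_k-F_k)\qquad(k\ge1). \tag{5.1.4}$$

**LEMMA V.1.** *For $\|U\|\le1$ and $k\ge1$,*

$$[F_0]_{0,\,5/6-\epsilon}+[F_k]_{k,\,9/10}+|q_k|_{1,\,13/15}+|H_k|_{1,\,1/4}+|H_{-1}|_{1,\,1/3}\le C.$$

*Moreover, $F_k$ is continuous across $\theta=k$, and $F_m=0$ at $\theta=m$.*

*Proof.* a. Say that a coefficient $G$ has *order* $\gamma$ if, for noninteger $\theta$,

$$|G|+|\nabla G|+|G_\theta|\le C|\rho|^Ce^{-\gamma r}.$$

Orders add under multiplication. By (5.1.1) and Lemma III.4, we have the following orders.

| Coefficient | Order |
|---|---|
| $1/b$ | $-1/3$ |
| $a,\ b,\ \nabla B,\ 1/B_\theta$, and the holomorphic coefficients of Lemma III.1 | $0$ |
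| $b-b^0,\ \ B_\rho-B^0_\rho,\ \ 1/B_\theta-1/\ell,\ \ N_k$ | $1/5$ |
| $s,\ \ \Lambda_k-L_k$ | $1/4$ |
| $w$ | $3/4$ |

Let $G$ have order $\gamma$, and let $\|p\|_{\gamma'}\le C$. By Leibniz's rule,

$$[Gp]_{k,\gamma+\gamma'-\epsilon}+[G\nabla p]_{k,\gamma+\gamma'-\epsilon}+[Gp_\theta]_{0,\gamma+\gamma'-\epsilon}\le C. \tag{5.1.5}$$

Suppose in addition that $k\ge1$ and that $G\to0$ as $\theta\to k$. Then

$$|G|\le C\omega|\rho|^Ce^{-\gamma r}\qquad\text{for }|\theta-k|\le\tfrac12,$$

which provides the factor $\omega$ in front of $p_{\theta\theta}$. In that case (5.1.5) holds with the norm $[\cdot]_{k,\gamma+\gamma'-\epsilon}$ for $Gp_\theta$ as well.

b. By (3.3.1), $P+X_0$ is $\partial_\theta$ times a coefficient of order $1/5$. The coefficients $\{s,w,w/b\}$ in (3.1.4) have order $1/4$. The remaining terms of (3.1.4) involve only $w'$, with coefficients of order $0$. Hence (5.1.5) gives the bound for $F_0$.

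c. Let $k\ge1$. We have

$$L_k(3bPw+A_cQw)=(3bP+\mu_kQ)w_k.$$

The operator on the right differs from $-(3b^0+\mu_k)X_k$ by an operator with coefficients of order $1/5$. So (3.1.3) and (5.1.4) give

$$F_k=Gw+G'\cdot\nabla w+G''w_\theta ,$$

with $G,G',G''$ of order $1/5$. The coefficients $G$ and $G'$ do not involve $B_\theta$ or $\ell$, so they are continuous in $\theta$.

The coefficient of $w_\theta$ on the left of (5.1.4) is $(\Lambda_kM-N_k)/B_\theta$. It tends to $0$ as $\theta\to k$, by the definition of $N_k$. Since $c_k$ also tends to $0$, so does $G''$.

The bound for $F_k$ now follows from a, because $\frac15+\frac34-2\epsilon>\frac9{10}$. Continuity across $\theta=k$ follows too. At $\theta=m$ we have $w=0$ and $\nabla w=0$, hence $F_m=0$.

d. At $\theta=-1$ and at $\theta=k$, we have

$$|w|_{1,3/4}+|\alpha|_{1,1/5}+|\nabla\alpha|_{1,1/5}\le C.$$

At $\theta=k$, moreover, $|s|_{1,1/4}\le C$. At $\theta=-1$ we have $s=e^{-\rho/3+\alpha/4}$, so

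$$|s|_{1,1/3}+|1/s|_{1,-1/3}\le C.$$

The remaining bounds follow from Lemma III.4 and the product rule. The largest term in $q_k$ is $s^2\alpha$, with exponent $\frac23+\frac15=\frac{13}{15}$. ∎

Define $\mathcal TU=(\tilde W,\tilde\alpha_i)$ by solving, with Propositions IV.3.1 and IV.3.2,

$$X_k\tilde w_k=F_k,\qquad \tilde w_k|_{\theta=m}=0\qquad(0\le k\le m),$$

$$\tilde w_k|_{\theta=-1}=q_k,\qquad \partial_\rho\tilde\alpha_k-\tfrac34\tilde\alpha_k=H_k\qquad(1\le k\le m),$$

$$\partial_\rho\tilde\alpha_{-1}-\tfrac43\tilde\alpha_{-1}=H_{-1}.$$

By Lemma V.1, for $k\ge1$ and all $i$,

$$\|\tilde w_0\|_{5/6-7\epsilon}+\|\tilde w_k\|_{13/15-6\epsilon}+|\tilde\alpha_i|_{2,\,1/4-2\epsilon}\le C.$$

Each exponent exceeds the corresponding exponent of $\mathcal X$ by more than $\epsilon$. Since $e^{-\epsilon r}<\delta$, we conclude that

$$\|U\|\le1\quad\Longrightarrow\quad\|\mathcal TU\|\le C\delta . \tag{5.1.6}$$

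The Lipschitz bound comes from holomorphy, as in Earle and Hamilton [14]. Along a complex line in the unit ball, the pointwise values of $\mathcal TU$ and of its derivatives depend holomorphically on the parameter. We apply Cauchy's inequality to each quantity entering the norm. By (5.1.6), $\mathcal T$ has Lipschitz constant at most $C\delta$ on the ball $\|U\|\le\frac12$.

We now fix $\delta$ small. Then $\mathcal T$ has a unique fixed point in this ball. It is real for real $(\rho,y)$, because $\mathcal T$ commutes with $U\mapsto\overline{U(\theta,\bar\rho,\bar y)}$.

At the fixed point, Lemma III.4 gives (P2) and (P3). By (5.1.2), $N_k=0$. Then (5.1.3) and (5.1.4) give $L_0\mathcal E=0$ and $\Lambda_k\mathcal E=0$ for all $k\geq1$. The matrix with rows $L_0,\Lambda_1,\dots,\Lambda_m$ is invertible, so (P1) holds as well.

**2.** *Proof of Theorems 1.1.1 and 1.1.2.* From now on $\rho$ is real and large, and $y$ is real with $|y|<\delta/2$.

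a. *The hypersurfaces.* We have $B_\theta>0$ and $3+B_\rho>0$. By (3.2.1), $t$ is a decreasing function of $\rho$ on each hypersurface $\theta=i$, and it tends to $0$ as $\rho\to\infty$. For small $t>0$, this hypersurface is therefore an analytic graph $s=s_i(t,y)$.

At fixed $(t,y)$, the variable $\theta$ increases with $s$, since $Q\theta=(3+B_\rho)/B_\theta>0$. Thus $w$ is a locally Lipschitz function on $s_{-1}\le s\le s_m$. It vanishes at $s=s_m$, and we extend it by zero for $s>s_m$. Set

$$\psi=\phi(s_{-1},t,y)=\phi(\hat s,t,y),\qquad \psi_k=\phi(s_k,t,y).$$

b. *The solution.* By Lemma II.1, $\phi_s>0$ where $s^2\ge t/2>0$. Hence $s\mapsto\phi$ maps $\{s\ge s_{-1}\}$ diffeomorphically onto $\{x\ge\psi\}$, and $\{s\le\hat s\}$ onto $\{x\le\psi\}$, near the origin.

For $t>0$, we define $u\circ\Phi=v+w$ on the first set and $u\circ\Phi=v$ on the second. For $t\le0$, we put $u=\bar u$.

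Since $s^3\le Ct$ on the support of $w$, we have

$$|w|\le Ce^{-3\rho/4}=C(st)^{3/4}\le Ct.$$

Since $b\to\mu_k$ on $\theta=k$, we have $\psi_k=\mu_kt+o(t)$. Together with (P2), this proves i) and ii) of Theorem 1.1.2.

c. *The shock.* The bound on $H_{-1}$ in Lemma V.1 and the integral formula for $\alpha_{-1}$ give $\alpha_{-1}=O(e^{-\rho/3})=O(t^{1/2})$. On $\Sigma$, therefore,

$$s=t^{1/2}+O(t),\qquad \hat s=-t^{1/2}+O(t),\qquad w=O(t^{9/8}).$$

It follows that

$$\psi=O(t^2),\qquad \psi_t=\sigma=O(t),\qquad \psi_y=\eta=O(t^{3/2}),$$

$$u_+-u_-=2t^{1/2}R_0+O(t),\qquad \lambda_0(u_\pm,z,\psi_y)=\mp t^{1/2}+O(t).$$

This proves iii) of Theorem 1.1.2 and the $C^1$ regularity of $\Sigma$ up to $\Gamma$. It also gives the Lax inequalities, because $\lambda_1$ stays close to $\mu_1>0$.

d. *The weak formulation.* We return to the original variables. Outside $\Sigma\cup\Gamma$, the function $u$ is locally Lipschitz and solves (0.1) almost everywhere. Near the points of $\{t=t_c(y)\}\setminus\Gamma$, it coincides with the analytic function $\bar u$. Across $\Sigma$, it satisfies the jump relations by (P3). So $u$ is a weak solution outside $\Gamma$.

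The crease has codimension two. Hence there are cutoff functions which vanish near $\Gamma$, tend to $1$ almost everywhere, and have gradients tending to $0$ in $L^1$. As $u$ is bounded, it is a weak solution in the whole neighbourhood.

e. *The entropy inequality.* We use a theorem of Lax [18]: for a system with a strictly convex entropy, a sufficiently weak jump in a simple, genuinely nonlinear family which satisfies the Rankine–Hugoniot conditions and the Lax inequalities satisfies the entropy inequality. This applies along $\Sigma$ near the origin. Outside $\Sigma\cup\Gamma$, the entropy balance holds with equality, by the chain rule. The same cutoff functions remove $\Gamma$. This proves iv) of Theorem 1.1.1 and completes the proof of both theorems. ∎
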